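\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{que}[prop]{Question}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{\it Remark}

\numberwithin{equation}{section}

\newcommand{\bk}{\Bbbk}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Lm}{L^{\times}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Div}{\mathrm{div}}

\begin{document}

\title[Nonscalar complexity of a general polynomial]
{On the gap between nonscalar complexity and the parameter count}
\author{Claude}
\date{Autonomous unpublished manuscript}

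\begin{abstract}
We show that in characteristic zero, evaluating a general polynomial of
large degree $n$ takes more than $\sqrt n+\sqrt n/(20\log_2 n)$ nonscalar
multiplications and divisions. Thus the parameter count of Paterson and
Stockmeyer is not attained. An explicit scheme matches this bound up to the
constant in the second term, so the complexity is
$\sqrt n+\Theta(\sqrt n/\log n)$. In contrast, every polynomial of degree
$n$ is a limit of polynomials of complexity $\sqrt n+O(n^{3/8})$.
\end{abstract}

\maketitle

\section{Introduction}

Given a rational function $f\in\bk(x)$ over a field $\bk$, its
\emph{nonscalar complexity} $L(f)$ is the least number of multiplications
and divisions needed to obtain $f$ from $1$ and $x$, when $\bk$-linear
combinations are free. The coefficients of these linear combinations may
depend on $f$ in any way. For a polynomial $f$ we write $\Lm(f)$ for the
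same quantity with divisions forbidden, so that $L(f)\leq\Lm(f)$. These
numbers measure the cost of evaluating $f$ at a large matrix, where products
and linear solves are much more expensive than linear combinations.

In 1973, Paterson and Stockmeyer \cite{ps73} proved that a general complex
polynomial $f$ of degree $n$ satisfies
\begin{equation}\label{eq_ps}
 \sqrt n-O(1)\leq L(f)\leq \Lm(f)\leq\sqrt{2n}+O(\log n)
\end{equation}
(see also \cite[Chapter 9]{bcs97}). The lower bound is a count of
parameters in the manner of Motzkin and Belaga: a computation with $m$ steps
involves only $m^2+O(m)$ scalars. When multiplications by scalars are
charged as well, the corresponding count is correct up to an additive
constant (see \cite[Section 4.6.4]{knu97} and \cite{ak26}). In the nonscalar
model, Sastre \cite{sas18} found schemes that improve on those of
\cite{ps73}. Jarlebring and Lorentzon \cite{jl25} proved that the set
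\[
 \Pi_m:=\{f\in\bC[x]\colon \Lm(f)\leq m\}
\]
has dimension exactly $m^2$ for $m\geq 3$, so a more careful count of all
parameters cannot improve \eqref{eq_ps}. For small $m$ they also studied by
computer the largest degree in which every polynomial belongs to $\Pi_m$, or
to its closure.
\medskip

The set $\Pi_m$ contains polynomials of degree up to $2^m$, and its
dimension does not tell us how it meets the polynomials of degree $n$. This
leaves the following question.

\begin{que}\label{mainque}
How far is the nonscalar complexity of a general polynomial of degree $n$
from the parameter count $\sqrt n$? In particular, is the difference
bounded?
\end{que}

Our main result is a lower bound that exceeds the parameter count by an
unbounded amount. As usual, a statement holds for a \emph{general} point if
it holds outside a proper Zariski closed subset.

\begin{thm}\label{mainthm}
Let $\bk$ be a field of characteristic $0$. For all sufficiently large $n$,
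a general polynomial $f\in\bk[x]$ of degree $n$ satisfies
\[
 L(f)>\sqrt n+\frac{\sqrt n}{20\log_2 n}.
\]
\end{thm}

The same bound holds for general rational functions with $n+1$ free
coefficients (see Theorem \ref{rational}). The second term in Theorem
\ref{mainthm} has the correct order of magnitude.

\begin{thm}\label{upper}
Over any field, every polynomial $f$ of degree at most $n$ satisfies
\[
 \Lm(f)\leq\sqrt n+\frac{\sqrt n}{\log_2 n}
 +O\left(\frac{\sqrt n\,\log\log n}{\log^2 n}\right).
\]
\end{thm}

In characteristic $0$, the answer to Question \ref{mainque} is therefore
$\Theta(\sqrt n/\log n)$, with or without divisions. We do not determine the
constant in this term.
\medskip

The answer changes if approximations are allowed. For a complex polynomial
$f$, the \emph{border complexity} $\Lb(f)$ is the least $m$ such that $f$
lies in the Zariski closure of $\Pi_m$. Another relaxation, natural for
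Taylor approximations of matrix functions, is to ask only for the correct
coefficients up to degree $n$. In both cases the parameter count is attained
up to a power-saving error.

\begin{thm}\label{border}
Let $f\in\bC[x]$ have degree at most $n$. Then
\begin{enumerate}
 \item $\Lb(f)\leq\sqrt n+O(n^{3/8})$.
 \item There is a polynomial $g\equiv f \pmod{x^{n+1}}$ with
 $\Lm(g)\leq\sqrt n+O(n^{3/8})$.
\end{enumerate}
\end{thm}

Together, these theorems give asymptotic answers to both questions studied
in \cite{jl25}.

\begin{cor}\label{degrees}
Let $d(m)$, respectively $\bar d(m)$, be the largest $n$ such that every
complex polynomial of degree at most $n$ lies in $\Pi_m$, respectively in
its closure. Then
\[
 \left(\tfrac1{20}-o(1)\right)\frac{m^2}{\log_2 m}\leq m^2-d(m)
 \leq(1+o(1))\frac{m^2}{\log_2 m},
 \qquad m^2-\bar d(m)=O(m^{7/4}).
\]
\end{cor}

The reason behind Theorem \ref{mainthm} is that a computation which uses
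nearly all of its parameters must keep multiplying nearly general
combinations of its earlier results. Its degrees should then grow
exponentially, while the output has degree only $n$. Degrees are hard to
control, however, because intermediate results of huge degree may cancel. We
replace the degree of the space $V$ of intermediate results by its
\emph{normalized dimensions} $h_\theta(V)=\dim(VP_\theta)/\theta$, where
$P_\theta$ is the space of polynomials of degree less than $\theta$. We show
that a step increases $h_\theta$ by $1$ as soon as $h_\theta$ is about twice
the number of parameters that the step gives up (see Theorem \ref{growth}).
This growth propagates from $\theta$ to $2\theta$. On the other hand, Koszul
relations in the differential of the computation force $h_\theta$ to be
small when $\theta$ is somewhat larger than $n$ (see Proposition
\ref{ceiling}). There are about $\log_2 n$ dyadic scales between $1$ and
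$n$, and this is the origin of the logarithm.

Theorems \ref{upper} and \ref{border} come from a single scheme whose
products are arranged in layers, each layer using linear combinations of all
earlier ones. Reusing products in this way is an idea from Boolean
complexity, where Nechiporuk \cite{nec62} determined the asymptotic number
of conjunctions needed when additions are free. The passage to a limit in
Theorem \ref{border}(1) is a first-order degeneration of the kind introduced
in \cite{bcrl79}.
\medskip

Section \ref{prelim} fixes notation and sets up algebraic families of
computations. Section \ref{sec_comp} contains the two estimates for
normalized dimensions. We deduce the main theorems in Section
\ref{sec_proofs} and give their consequences, including Corollary
\ref{degrees}, in Section \ref{sec_appl}. The layered scheme is elementary
and is constructed in Appendix \ref{app}.

\section{Preliminaries}\label{prelim}

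\subsection{Notations}
In Sections \ref{prelim} and \ref{sec_comp}, the field $\bk$ is
algebraically closed of characteristic $0$. For an integer $\theta\geq0$,
let $P_\theta\subset\bk[x]$ be the $\theta$-dimensional space of polynomials
of degree less than $\theta$. For subspaces $V,V'\subset\bk(x)$, the product
$VV'$ is the linear span of all products $vv'$ with $v\in V$ and $v'\in V'$.
For a divisor $D$ on $\bP^1$ we set
\[
 H^0(D):=\{w\in\bk(x)^*\colon\Div(w)+D\geq0\}\cup\{0\},
\]
a space of dimension $\max(\deg D+1,0)$. All implied constants in this paper
are absolute.

We use two standard facts about a morphism $\varphi:X\to X'$ of irreducible
varieties. First, every component of a nonempty fiber has dimension at least
$\dim X-\dim X'$ \cite[Exercise II.3.22]{har77}. Second, at a general point
of $X$ the rank of $d\varphi$ equals the dimension of the image of $\varphi$
\cite[Lemma III.10.5]{har77}. The second fact, generic smoothness, is the
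only place where the characteristic matters.

\subsection{Computations and their differentials}
A \emph{computation of length $m$} consists of a \emph{type}
$(\circ_1,\dots,\circ_m)$, where each $\circ_j$ is multiplication or
division, and of scalars $c_{ji},c'_{ji},c''_i\in\bk$. Starting from
$b_{-1}=1$ and $b_0=x$, it forms
\[
 u_j=\sum_{i=-1}^{j-1}c_{ji}b_i,\qquad v_j=\sum_{i=-1}^{j-1}c'_{ji}b_i,\qquad
 b_j=u_j\circ_j v_j\qquad(1\leq j\leq m),
\]
and its \emph{output} is $F=\sum_{i=-1}^m c''_ib_i$. Let
$B_j\subset\bk(x)$ be the span of $b_{-1},\dots,b_j$. We call the
computation \emph{reduced} if it never divides by zero and
$b_{-1},\dots,b_m$ are linearly independent. In that case $\dim B_j=j+2$ and
all $u_j,v_j$ are nonzero. A step with $b_j\in B_{j-1}$ can be deleted, so
every $f$ is the output of a reduced computation of length $L(f)$.

Fix the length and the type. The scalars form a vector space $\cA$ with
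\[
 \dim\cA=\sum_{j=1}^m2(j+1)+(m+2)=m^2+4m+2.
\]
Clearing denominators step by step, we write each $b_j$ and $F$ as a
quotient of two polynomials in $x$ and the scalars. The denominators are
nonzero in $\bk[x]$ as long as no division by zero occurs. It follows that
the reduced computations form an open subset $\cU\subset\cA$. It also
follows that $\dim(B_jP_\theta)$ is the rank of a matrix of polynomials in
the scalars, so it is lower semi-continuous on $\cU$.

At a point of $\cU$, the basis $(b_i)$ identifies
\begin{equation}\label{eq_split}
 \cA=\bigoplus_{j=1}^m(B_{j-1}\oplus B_{j-1})\oplus B_m .
\end{equation}
Differentiating the output with respect to the scalars gives a $\bk$-linear
map $dF:\cA\to\bk(x)$. The next statement is the chain rule in the form
familiar from \cite{bs83}.

\begin{prop}\label{chain}
On each summand of \eqref{eq_split}, the map $dF$ is multiplication by an
element of $\bk(x)$.
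\end{prop}

\begin{proof}
On $B_m$ it is the inclusion. Suppose that we vary the scalars of $u_j$ in
the direction $w\in B_{j-1}$ and keep all other scalars fixed. The
derivative of $b_i$ is zero for $i<j$, and the derivative of $b_j$ is $v_jw$
or $w/v_j$. By the product and quotient rules and induction, the derivative
of every later $b_i$ is $w$ times a rational function independent of $w$.
The same is then true of $F$. The argument for $v_j$ is identical.
\end{proof}

\subsection{Dominant families of computations}
For $0\leq d\leq n$, let $\cR_{n,d}$ be the set of coprime pairs $(A,Q)$ of
polynomials such that $\deg A\leq n-d$ and $Q$ is monic of degree $d$. It is
a dense open subset of an affine space of dimension $n+1$. For $d=0$ it is
the space of polynomials of degree at most $n$.

\begin{defn}
A \emph{dominant family} of length $m$ over $\cR_{n,d}$ is an irreducible
locally closed subset $Z\subset\cU\times\cR_{n,d}$ on which $F=A/Q$ and
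which dominates $\cR_{n,d}$. Its \emph{excess} is
\[
 \Delta:=\dim\cA-(n+1)=m^2+4m+1-n.
\]
Let $Z_j$ be the closure of the image of $Z$ under the projection to the
scalars of the first $j$ steps, so that $Z_0$ is a point. The \emph{defect}
of step $j$ is
\[
 \epsilon_j:=2(j+1)-(\dim Z_j-\dim Z_{j-1})\geq0.
\]
\end{defn}

\begin{prop}\label{family}
\begin{enumerate}
 \item If the pairs $(A,Q)$ with $L(A/Q)\leq m_0$ are Zariski dense in
 $\cR_{n,d}$, then there is a dominant family of some length $m\leq m_0$.
 \item Every dominant family satisfies $\sum_{j=1}^m\epsilon_j\leq\Delta$.
 In particular, $\Delta\geq0$.
 \item At a general point of a dominant family, the image of $dF$ contains
 $Q^{-2}P_{n+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For each length and type, the equation $F=A/Q$ defines a closed subset
of $\cU\times\cR_{n,d}$. For lengths at most $m_0$, these subsets have
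finitely many irreducible components in total. The union of their images is
dense, so one of them is dominant.

(2) The output determines the pair $(A,Q)$, so $Z\to\cA$ is injective. Hence
\[
 n+1\leq\dim Z\leq\dim Z_m+(m+2)=\dim\cA-\sum_{j=1}^m\epsilon_j.
\]

(3) By generic smoothness, every tangent vector
$(\dot A,\dot Q)\in P_{n-d+1}\oplus P_d$ of $\cR_{n,d}$ lifts to a tangent
vector of $Z$. Differentiating $F=A/Q$ along the lift shows that the image
of $dF$ contains $Q^{-2}(\dot AQ-A\dot Q)$. If $\dot AQ=A\dot Q$, then $Q$
divides $\dot Q$, so $\dot Q=0$ and $\dot A=0$. Thus
$(\dot A,\dot Q)\mapsto\dot AQ-A\dot Q$ is an injective map to $P_{n+1}$,
and it is surjective for dimension reasons.
\end{proof}

\section{Comparison of normalized dimensions and defects}\label{sec_comp}

\subsection{Growth of normalized dimensions}
\begin{defn}
Let $V\subset\bk(x)$ be a finite-dimensional subspace and let $\theta\geq1$
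be an integer. The \emph{normalized dimension of $V$ at scale $\theta$} is
\[
 h_\theta(V):=\frac{\dim(VP_\theta)}{\theta}.
\]
\end{defn}

Directly from the definition,
\begin{equation}\label{eq_scale}
 h_1(V)=\dim V,\qquad h_{2\theta}(V)\geq\tfrac12h_\theta(V).
\end{equation}
If $V'\subset V$ has codimension $e$, then
\begin{equation}\label{eq_codim}
 h_\theta(V')\leq h_\theta(V)\leq h_\theta(V')+e.
\end{equation}
We say that $b\in\bk(x)$ is \emph{$\theta$-dependent on $V$} if
$pb\in VP_\theta$ for some nonzero $p\in P_\theta$. This is equivalent to
$h_\theta(V+\bk b)<h_\theta(V)+1$.

The goal of this subsection is to show that a step of small defect produces
a function which is not $\theta$-dependent on the earlier ones.

\begin{thm}\label{growth}
Let $Z$ be a dominant family of length $m$, and fix $\theta\geq1$ and
$1\leq j\leq m$. At a general point of $Z$,
\[
 h_\theta(B_{j-1})>2\epsilon_j+4\quad\textrm{ implies }\quad
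 h_\theta(B_j)=h_\theta(B_{j-1})+1.
\]
\end{thm}

\begin{proof}
The spaces $B_{j-1}$ and $B_j$ depend only on the scalars of the first $j$
steps. By semi-continuity, there is a dense open subset
$Z_j^\circ\subset Z_j$ on which these steps form a reduced computation and
on which $h_\theta(B_{j-1})$ and $h_\theta(B_j)$ are constant. A general
point of $Z$ maps to a point $z\in Z_j^\circ$. Let $Y$ be an irreducible
component of the fiber of $Z_j^\circ\to Z_{j-1}$ through $z$.

The space $V:=B_{j-1}$ and its basis are constant along $Y$. So
$(u_j,v_j)$ identifies $Y$ with a locally closed subset of $V\times V$.
Since $\dim V=j+1$ and $\dim Y\geq\dim Z_j-\dim Z_{j-1}$, its codimension is
at most $\epsilon_j$. If $h_\theta(B_j)<h_\theta(B_{j-1})+1$ at $z$, then the
same holds on all of $Y$. Thus $u\circ_jv$ is $\theta$-dependent on $V$ for
every $(u,v)\in Y$, and Lemma \ref{onestep} below gives
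$h_\theta(V)\leq2\epsilon_j+4$.
\end{proof}

It remains to analyze a single step. The comparison of pole orders in the
first case of the proof is a variant of the usual leading-term proof of
$\dim(VV')\geq\dim V+\dim V'-1$.

\begin{lem}\label{onestep}
Let $V\subset\bk(x)$ be a finite-dimensional subspace, and let $\circ$ be
multiplication or division. Let $Y\subset V\times V$ be an irreducible
locally closed subset of codimension at most $\epsilon$, consisting of pairs
of nonzero functions. If $u\circ v$ is $\theta$-dependent on $V$ for every
$(u,v)\in Y$, then
\[
 h_\theta(V)\leq2\epsilon+4.
\]
\end{lem}

\begin{proof}
Let $\Sigma\subset\bP^1$ be the finite set consisting of $\infty$ and of all
poles of elements of $V$. For $u\in V$ we write
$Y_u:=\{v\in V\colon(u,v)\in Y\}$.
\medskip

\emph{Case 1: $\circ$ is multiplication.}
After replacing $Y$ by a dense open subset, we may assume that $u$ has the
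same pole divisor $D$ for all $(u,v)\in Y$. Let $V':=V\cap H^0(D)$, and let
$e$ be its codimension in $V$. Then $Y\subset V'\times V$, so
$e\leq\epsilon$. Fix $u$ with $Y_u\neq\emptyset$. We have
\[
 \dim Y_u\geq\dim Y-\dim V'\geq\dim V-(\epsilon-e).
\]
By assumption, the locally closed set
\[
 \Gamma:=\{(v,p)\in Y_u\times(P_\theta\setminus\{0\})\colon puv\in VP_\theta\}
\]
surjects onto $Y_u$. Choose an irreducible component of $\Gamma$ whose image
has dimension $\dim Y_u$, and let $(v,p)$ be a general point of it. By
generic smoothness, the tangent space of this component at $(v,p)$ projects
onto a subspace $V''\subset V$ of codimension at most $\epsilon-e$. Every
tangent vector $(\dot v,\dot p)$ satisfies
\[
 pu\dot v+\dot puv\in VP_\theta .
\]
Hence $puV''\subset\widetilde VP_\theta$, where $\widetilde V:=V+\bk uv$.

Choose $c\in\bk$ such that $\tilde u:=u+c$ does not vanish at any point of
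$\Sigma$. The pole divisor of $\tilde u$ is still $D$. Since
$pV''\subset VP_\theta$, we also have
$p\tilde uV''\subset\widetilde VP_\theta$, and therefore
\[
 p\tilde u\,V''P_\theta\subset\widetilde VP_{2\theta}.
\]
The subspace $V'P_{2\theta}$ has codimension at most $2\theta(e+1)$ in
$\widetilde VP_{2\theta}$. Consequently
\[
 N:=\{w\in V''P_\theta\colon p\tilde uw\in V'P_{2\theta}\}
\]
has codimension at most $2\theta(e+1)$ in $V''P_\theta$.

We claim that $pN\subset P_{2\theta}$. Let $w\in N$. The function $pw$ is
regular outside $\Sigma$, because $w\in VP_\theta$. At a point of $\Sigma$,
the order of $\tilde u$ is exactly the negative of the coefficient of $D$.
So every element of $\tilde u^{-1}V'$ is regular at every point of $\Sigma$.
As $pw\in\tilde u^{-1}V'P_{2\theta}$, the function $pw$ is regular at the
finite points of $\Sigma$, and its pole at $\infty$ has order less than
$2\theta$. This proves the claim, and so $\dim N\leq2\theta$.

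We conclude that $h_\theta(V'')\leq2(e+1)+2$. By \eqref{eq_codim},
\[
 h_\theta(V)\leq(2e+4)+(\epsilon-e)\leq2\epsilon+4.
\]

\emph{Case 2: $\circ$ is division.}
Fix $u$ with $Y_u\neq\emptyset$, and let $Y'$ be an irreducible component of
$Y_u$. Its codimension in $V$ is at most $\epsilon$. Let $\Sigma'$ be the
union of $\Sigma$ and the zeros of $u$. After replacing $Y'$ by a dense open
subset, we may assume that the divisor
\[
 D':=-\sum_{a\in\Sigma'}\ord_a(v)\,[a]
\]
is the same for all $v\in Y'$. Each such $v$ is regular outside $\Sigma'$.
So $v\in H^0(D')$, and $\deg D'$ is the number of zeros of $v$ outside
$\Sigma'$, counted with multiplicity. Choose a nonzero $p\in P_\theta$ with
$pu/v\in VP_\theta$. Outside $\Sigma'$ the function $pu/v$ is regular and
$u$ is a unit. Hence $\deg D'\leq\deg p<\theta$.

The subspace $V':=V\cap H^0(D')$ contains $Y'$, so its codimension is at
most $\epsilon$. Moreover $V'P_\theta\subset H^0(D'+(\theta-1)[\infty])$,
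which gives $h_\theta(V')\leq2$. By \eqref{eq_codim} we get
$h_\theta(V)\leq\epsilon+2$.
\end{proof}

\subsection{Normalized dimensions at large scales}
So far we have used only the dimensions of the varieties $Z_j$. We now use
the fact that the outputs fill a dense subset of $\cR_{n,d}$.

\begin{prop}\label{ceiling}
Let $Z$ be a dominant family over $\cR_{n,d}$ of length $m$ and excess
$\Delta$. At a general point of $Z$, for all $0\leq i<m$ and $\theta>n$ we
have
\[
 h_\theta(B_i)\leq1+\frac{\Delta}{m-i}+\frac{(m+2)n}{\theta}.
\]
\end{prop}

\begin{proof}
Let $U\subset B_i$ be maximal among the subspaces for which the
multiplication map $U\otimes P_{n+1}\to\bk(x)$ is injective. Put
$k:=\dim U\geq1$. We first show that
\begin{equation}\label{eq_koszul}
 (k-1)(m-i)\leq\Delta.
\end{equation}
Consider the linear map
\[
 \Psi:U\otimes\cA\to\bk(x),\qquad w\otimes\xi\mapsto w\cdot dF(\xi).
\]
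By Proposition \ref{family}(3), there is a subspace $R\subset\cA$ which $dF$
maps isomorphically onto $Q^{-2}P_{n+1}$. Its codimension is $\Delta$. By
the choice of $U$, the map $\Psi$ is injective on $U\otimes R$. Hence
$\dim\ker\Psi\leq k\Delta$.

On the other hand, $U$ is contained in each of the $2(m-i)$ summands
$B_{j-1}$ of \eqref{eq_split} with $j>i$. Let $\iota:U\to\cA$ be any one of
these inclusions. By Proposition \ref{chain}, the map $dF\circ\iota$ is
multiplication by a rational function. Therefore
\[
 w\otimes\iota(w')-w'\otimes\iota(w)\in\ker\Psi
 \qquad\textrm{for all }w,w'\in U.
\]
As $\iota$, $w$ and $w'$ vary, these tensors span a space of dimension
$2(m-i)\binom k2$. Thus $k(k-1)(m-i)\leq k\Delta$, which is
\eqref{eq_koszul}.

Now let $w\in B_i\setminus U$. By the maximality of $U$, there is a nonzero
$p\in P_{n+1}$ with $pw\in UP_{n+1}$. The subspace $pP_{\theta-n}$ has
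codimension $n$ in $P_\theta$, and multiplication by $w$ maps it into
$UP_\theta$. So the image of $wP_\theta$ in $\bk(x)/UP_\theta$ has dimension
at most $n$. Letting $w$ run over a basis of a complement of $U$ in $B_i$,
we obtain
\[
 \dim(B_iP_\theta)\leq k\theta+(m+2)n.
\]
Together with \eqref{eq_koszul}, this gives the assertion.
\end{proof}

\section{Proofs and applications}

\subsection{Proofs}\label{sec_proofs}
We prove the lower bound for rational functions. Polynomials are the case
$d=0$.

\begin{thm}\label{rational}
Let $\bk$ be a field of characteristic $0$. For all sufficiently large $n$
and all $0\leq d\leq n$, a general pair $(A,Q)\in\cR_{n,d}$ satisfies
\[
 L(A/Q)>\sqrt n+\frac{\sqrt n}{20\log_2 n}.
\]
\end{thm}

\begin{proof}
Extending the field does not increase $L$, and the $\bk$-points of an affine
space are Zariski dense over $\bar\bk$. So we may assume that $\bk$ is
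algebraically closed. Put $\ell:=\log_2n$. All terms $o(1)$ below are
bounded by functions of $n$ alone that tend to $0$.

Suppose that the assertion fails. By Proposition \ref{family}(1), there is a
dominant family $Z$ of length $m\leq\sqrt n+\sqrt n/(20\ell)$. Its excess
satisfies
\[
 0\leq\Delta=m^2+4m+1-n\leq(1+o(1))\frac{n}{10\ell},
\]
and in particular $m=(1+o(1))\sqrt n$. Set
\[
 H:=\left\lceil\frac{2\sqrt n}{5\ell}\right\rceil,\qquad
 r:=\lceil\log_2(n\ell)\rceil,\qquad
 i:=m-\left\lceil\frac{m}{\sqrt\ell}\right\rceil.
\]
We fix a point of $Z$ at which Proposition \ref{ceiling} holds, and at which
Theorem \ref{growth} holds for all $j$ and all
$\theta\in\{1,2,4,\dots,2^r\}$.

Call step $j$ \emph{good} if $2\epsilon_j+4<H$. By Proposition
\ref{family}(2), the number of steps that are not good is at most
\[
 \frac{2\Delta}{H-4}\leq\left(\tfrac12+o(1)\right)\sqrt n.
\]
So at least $(\frac12-o(1))\sqrt n$ of the first $i$ steps are good. Since
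$(r+1)H=(\frac25+o(1))\sqrt n$, for $0\leq t\leq r$ we may define $j_t\leq i$
to be the index of the $(t+1)H$-th good step.

We show by induction that
\begin{equation}\label{eq_ind}
 h_{2^t}(B_{j_t})\geq H\qquad(0\leq t\leq r).
\end{equation}
For $t=0$ this holds because $h_1(B_{j_0})=j_0+2$. Assume \eqref{eq_ind} for
some $t$. Then $h_{2^t}(B_{j-1})\geq H$ for all $j>j_t$. By Theorem
\ref{growth}, every good step after $j_t$ increases $h_{2^t}$ by $1$, and no
step decreases it. If $t<r$, it follows that $h_{2^t}(B_{j_{t+1}})\geq2H$.
Then \eqref{eq_scale} gives \eqref{eq_ind} for $t+1$.

For $t=r$, the same argument shows that every good step after $j_r$
increases $h_{2^r}$ by $1$. Hence
\[
 h_{2^r}(B_i)\geq\left(\tfrac12-\tfrac25-o(1)\right)\sqrt n.
\]
But $2^r\geq n\ell$, so Proposition \ref{ceiling} gives
\[
 h_{2^r}(B_i)\leq1+\frac{\Delta\sqrt\ell}{m}+\frac{m+2}{\ell}
 =O\left(\sqrt{n/\ell}\right).
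\]
For large $n$ these two estimates contradict each other.
\end{proof}

Theorem \ref{mainthm} is now proved. The upper bounds follow from
Proposition \ref{scheme} by two choices of its parameters $S$, $W$ and $q$.
We use the quantities $K$, $M$, $D$, $E$ and $n_1$ defined there.

\begin{proof}[Proof of Theorem \ref{upper}]
We may assume that $n$ is large. Put $\ell:=\log_2n$ and
\[
 W:=\lceil\ell^2\rceil,\qquad S:=\lfloor\ell/2-6\log_2\ell\rfloor.
\]
Let $q$ be the least positive integer for which
$n_1=W^2q^4(S-1)(S-3/W)$ is at least $n$. Then $q\geq n^{1/5}$, and
$n_1=(1+O(1/q))n$ by minimality. Since $n_1=M^2(1-\frac1S)(1-\frac3{WS})$,
we get
\[
 M=\sqrt n\left(1+\frac1{2S}+O(\ell^{-2})\right)
 =\sqrt n\left(1+\frac1\ell+O\left(\frac{\log\ell}{\ell^2}\right)\right).
\]
Moreover,
\[
 E=\frac Mq+\frac MW+O(\ell^2)=O\left(\frac{\sqrt n}{\ell^2}\right),\qquad
 2^SD\leq\frac{\sqrt n}{\ell^6}\,WM=O\left(\frac n{\ell^4}\right).
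\]
The theorem now follows from Proposition \ref{scheme}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{border}]
For large $n$, take $W=q=\lceil n^{1/8}\rceil$, so that $K=q^3$, and take
$S=\lceil\sqrt n/K\rceil+1$. Then $n_1\geq K^2(S-1)^2\geq n$ and
$M\leq\sqrt n+2K$. Each of $K$, $E$ and $\sqrt D$ is $O(n^{3/8})$. We
conclude by parts (2) and (3) of Proposition \ref{scheme}.
\end{proof}

\subsection{Applications}\label{sec_appl}
We begin with the degrees covered by $\Pi_m$ and by its closure.

\begin{proof}[Proof of Corollary \ref{degrees}]
Fix $\eta>0$ and let $n=\lfloor m^2-(1+\eta)m^2/\log_2m\rfloor$. Then
$\log_2n=(2+o(1))\log_2m$, and the bound of Theorem \ref{upper} is at most
$m$ for large $m$. This proves the upper bound for $m^2-d(m)$. For $n=d(m)$,
Theorem \ref{mainthm} gives $m^2>n(1+1/(10\log_2n))$. In particular $n<m^2$,
so $m^2>n(1+1/(20\log_2m))$, and the lower bound follows.

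Theorem \ref{border}(1) gives $\bar d(m)\geq m^2-O(m^{7/4})$. In the other
direction, $\bar d(m)+1\leq\dim\Pi_m\leq m^2+4m+2$.
\end{proof}

For a general tensor, rank and border rank agree. The analogous statement
for polynomials of a given degree fails by an unbounded amount.

\begin{thm}\label{gap}
Let $n$ be sufficiently large, and let $f\in\bC[x]$ be a polynomial of
degree $n$ which is general, or whose $n+1$ coefficients are algebraically
independent over $\bQ$. Then
\[
 L(f)-\Lb(f)=\Theta\left(\frac{\sqrt n}{\log n}\right).
\]
\end{thm}

\begin{proof}
Since $\dim\Pi_m\leq m^2+4m+2$, a general $f$ has $\Lb(f)\geq\sqrt n-2$. So
the assertion for general $f$ follows from Theorems \ref{mainthm},
\ref{upper} and \ref{border}. Both $L$ and $\Lb$ are invariant under field
automorphisms of $\bC$. If the coefficients of $f$ are algebraically
independent, then the conjugates of $f$ are Zariski dense, and the assertion
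for $f$ follows from the general case.
\end{proof}

\begin{rem}
The proof of Theorem \ref{mainthm} needs both estimates of Section
\ref{sec_comp} at the same computation, which is why it does not apply to
the relaxations in Theorem \ref{border}. For border complexity, we use the
image of $dF$ at one special computation, and Theorem \ref{growth} says
nothing about such a point. For computation modulo $x^{n+1}$, the image of
$dF$ only has to surject onto $\bk[x]/(x^{n+1})$, and the proof of
Proposition \ref{ceiling} breaks down.
\end{rem}

\appendix
\section{A layered evaluation scheme}\label{app}

Here $\bk$ is an arbitrary field. We use two elementary bounds. Repeated
squaring computes $x^e$ with $O(\log(e+2))$ multiplications. A polynomial of
degree less than $t^2$ can be computed with $2t$ multiplications, by forming
$x^2,\dots,x^t$ and applying Horner's rule in $x^t$ \cite{ps73}.

\begin{prop}\label{scheme}
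Let $S\geq2$, $W\geq3$ and $q\geq1$ be integers. Put
\begin{gather*}
 K:=Wq^2,\qquad M:=SK,\qquad D:=WM,\\
 E:=S(Wq+q^2+\log_2D),\qquad n_1:=K^2(S-1)(S-3/W).
\end{gather*}
Let $f\in\bk[x]$ have degree at most $n_1$. Then
\begin{enumerate}
 \item $\Lm(f)\leq M+O(E+\sqrt{2^SD})$.
 \item There is a polynomial $g\equiv f\pmod{x^{n_1+1}}$ with
 $\Lm(g)\leq M+O(E+\sqrt D)$.
 \item If $\bk=\bC$, then $\Lb(f)\leq M+O(E+\sqrt D)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the products.}
Divide $\{1,\dots,M\}$ into $S$ consecutive \emph{layers} of size $K$,
numbered $0,\dots,S-1$. For $j$ in layer $s$ put $k:=sK$, the number of
indices in earlier layers. We can write uniquely
\[
 j=k+W(qy-z)+w,\qquad1\leq y,z\leq q,\quad1\leq w\leq W.
\]
For $s\geq1$ define
\[
 \alpha_j:=D+wk-Wz,\qquad\beta_j:=D+k-w(k-1)+Wqy.
\]
Using $Wq\leq K\leq k$ and $Wk<D$, we find
\begin{equation}\label{eq_ab}
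 \alpha_j+\beta_j=2D+j,\qquad1\leq\alpha_j,\beta_j\leq2D.
\end{equation}
In layer $0$ set $b_j:=x^{2D+j}$. In the other layers set
\begin{equation}\label{eq_gate}
 b_j:=\Big(x^{\alpha_j}+\sum_{i=1}^kc_{ji}b_i\Big)
 \Big(x^{\beta_j}+\sum_{i=1}^kc'_{ji}b_i\Big),
\end{equation}
where $c=(c_{ji},c'_{ji})$ is a collection of scalars. By \eqref{eq_ab} and
induction, for every $c$ the lowest terms of the two factors are
$x^{\alpha_j}$ and $x^{\beta_j}$, and the lowest term of $b_j$ is
$x^{2D+j}$. Also by induction, $\deg b_j\leq3\cdot2^sD$ in layer $s$.
\medskip

\emph{Step 2: the output.}
Divide $\{K+1,\dots,M\}$ into consecutive blocks $J_1,\dots,J_T$ of size
$W$, where $T=(S-1)q^2$. On a block $J_t$, the numbers $k=k_t$, $y$ and $z$
are constant, and $w$ runs from $1$ to $W$. As $j$ runs over $J_t$ and $i$
over $1,\dots,k$, the sums $\alpha_j+i$ and $\beta_j+i$ fill the integer
intervals
\begin{gather*}
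 [D+k+1-Wz,\ D+k+Wk-Wz],\\
 [D+k+1-Wk+W+Wqy,\ D+k+1+Wqy],
\end{gather*}
respectively. We have $Wz\leq K$ and $W+Wqy\leq2K<Wk$. So both intervals
contain $D+k+1$, and their union contains
\[
 I_t:=[D+k_t-Wk_t+2K+1,\ D+k_t+Wk_t-K].
\]
The interval $I_t$ has $2Wk_t-3K>0$ elements, and
\[
 \sum_{t=1}^T\#I_t=q^2\sum_{s=1}^{S-1}(2WsK-3K)=n_1.
\]
Put $\lambda_1:=0$, and choose $\lambda_{t+1}$ so that
$\lambda_{t+1}+I_{t+1}$ starts immediately after $\lambda_t+I_t$ ends.
Explicitly,
\[
 \lambda_{t+1}-\lambda_t=W(k_t+k_{t+1})-(k_{t+1}-k_t)-3K.
\]
Since $k_{t+1}-k_t\in\{0,K\}$, these differences lie between $1$ and $2D$
and take at most $2S$ values. The intervals $2D+\lambda_t+I_t$ partition
$[n_0,n_0+n_1-1]$, where $n_0:=2D+\min I_1$ satisfies $1\leq n_0\leq3D+1$.
In particular $\lambda_T\leq n_0+n_1$. We define
\[
 F_c:=\sum_{t=1}^Tx^{\lambda_t}\sum_{j\in J_t}b_j.
\]

In each layer, the exponents $\alpha_j$ form a set of the shape
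\[
 \{e_0+ae_1+a'e_2\colon0\leq a<W,\ 0\leq a'<q\},\qquad
 0\leq e_0,e_1,e_2\leq2D,
\]
and so do the exponents $\beta_j$. The corresponding monomials cost
$O(Wq+\log D)$ multiplications per layer. The polynomials $b_1,\dots,b_M$
then cost $M+O(\log D)$ multiplications. Finally, Horner's rule with the
multipliers $x^{\lambda_{t+1}-\lambda_t}$ produces $F_c$ with
$T+O(S\log D)$ more. Hence
\begin{equation}\label{eq_cost}
 \Lm(F_c)\leq M+O(E)\qquad\textrm{for every }c.
\end{equation}

\emph{Step 3: prescribing coefficients.}
For $j\in J_t$, give $c_{ji}$ the \emph{weight} $2D+\lambda_t+\beta_j+i$ and
give $c'_{ji}$ the weight $2D+\lambda_t+\alpha_j+i$. By Step 2, every
integer in $[n_0,n_0+n_1-1]$ is the weight of some scalar. We claim that,
for any $c$, adding $\delta$ to a scalar of weight $\nu$ changes $F_c$ by
$\delta x^\nu$ modulo $x^{\nu+1}$.

By symmetry it suffices to treat $c_{ji}$ with $j\in J_t$. Put
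$e:=2D+\beta_j+i$. By Step 1, the polynomial $b_j$ changes by $\delta x^e$
modulo $x^{e+1}$. The other products in the same or in earlier layers do not
change. For $j'$ in a later layer, both factors of $b_{j'}$ change by
multiples of $x^e$, by induction on the layer. These factors are divisible
by $x$ before and after the change, so $b_{j'}$ changes by a multiple of
$x^{e+1}$. Such a $j'$ lies in a block $J_{t'}$ with
$\lambda_{t'}\geq\lambda_t$, and the claim follows.

We now adjust one scalar of each weight $n_0,n_0+1,\dots,n_0+n_1-1$, in this
order. This yields a $c$ for which $F_c$ and $f$ have the same coefficients
in all these degrees. Thus
\[
 f=F_c+f_0+x^{n_0+n_1}f_1,\qquad\deg f_0<n_0.
\]
We have $\deg f<n_0+n_1$ and $\deg F_c\leq\lambda_T+3\cdot2^{S-1}D$, so
$\deg f_1\leq3\cdot2^{S-1}D$. The polynomial $f_0$ costs $O(\sqrt D)$
multiplications. Since $n_1\leq M^2$, the polynomial $x^{n_0+n_1}f_1$ costs
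$O(\sqrt{2^SD}+\log D)$. Together with \eqref{eq_cost}, this proves (1).
Taking $g:=F_c+f_0$ proves (2).
\medskip

\emph{Step 4: the limit.}
Let $F_0$ be the output when all scalars vanish, namely
\[
 F_0=x^{2D+K}(x+x^2+\dots+x^W)\sum_{t=1}^Tx^{\lambda_t+(t-1)W}.
\]
Consecutive exponents in the last sum have at most $2S$ distinct
differences, each at most $3D$. Hence $\Lm(F_0)=O(E)$. At $c=0$, formula
\eqref{eq_gate} shows that the partial derivative of $F_c$ with respect to a
scalar of weight $\nu$ is exactly $x^\nu$. Let $f_{\mathrm{low}}$ be the
part of $f$ of degree less than $n_0$. We can therefore choose $c$ such that
\[
 F_{\tau c}\equiv F_0+\tau(f-f_{\mathrm{low}})\pmod{\tau^2}
 \qquad\textrm{in }\bC[x,\tau].
\]
Then $G_\tau:=f_{\mathrm{low}}+(F_{\tau c}-F_0)/\tau$ is a polynomial in $x$
and $\tau$ with $G_0=f$. For every $\tau\in\bC\setminus\{0\}$, the bound
\eqref{eq_cost} gives $\Lm(G_\tau)\leq M+O(E+\sqrt D)$. Letting $\tau\to0$
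proves (3).
\end{proof}

\end{document}
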